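\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{geometry}
\newcommand{\leqs}{\leqslant}
\newcommand{\geqs}{\geqslant}
\newcommand{\M}{\mathcal M}
\newcommand{\E}{\mathbb E}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}

\begin{document}

\title[The constant in upper bounds for moments of zeta]{Fractional moments of the Riemann zeta function are at most $6/5$ of their conjectured size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show unconditionally that, for large $T$ and all real $0\leqs k\leqs 2$, the $2k$th moment of the Riemann zeta function is at most $6/5$ times the Keating--Snaith prediction. The factor tends to $1$ as $k$ approaches $0$, $1$ or $2$, and we obtain an asymptotic formula as $k\to1$. This sharpens the order of magnitude bound of Heap, Radziwi{\l\l} and Soundararajan.
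\end{abstract}

\maketitle

\section{Introduction}

For real $k\geqs0$ and large $T$, put
$$
I_k(T)=\int_T^{2T}|\zeta(\tfrac12+it)|^{2k}\,dt .
$$
Keating and Snaith \cite{KS} conjectured that $I_k(T)\sim c_kT(\log T)^{k^2}$, where
$$
c_k=g_k\mathfrak S_k,\qquad g_k=\frac{G(1+k)^2}{G(1+2k)},\qquad
\mathfrak S_k=\prod_p\Big(1-\frac1p\Big)^{k^2}\sum_{n\geqs0}\frac{\tau_k(p^n)^2}{p^n}.
$$
Here $G$ is the Barnes function, and $\tau_\alpha(n)$ denotes the $n$th Dirichlet coefficient of $\zeta(s)^\alpha$. Thus $g_0=g_1=1$ and $g_2=1/12$. For $k>0$ the conjecture is known only in the classical cases $k=1$ and $k=2$.

More is known about the order of magnitude. The lower bound $I_k(T)\gg_kT(\log T)^{k^2}$ holds for every $k>0$ (see \cite{RS,HS}). On the Riemann Hypothesis, Harper \cite{Ha} obtained the matching upper bound by developing a method of Soundararajan \cite{S}. Without any hypothesis, the upper bound was proved for $k=1/n$ by Heath-Brown \cite{HB1}, for $k=1+1/n$ by Bettin, Chandee and Radziwi{\l\l} \cite{BCR}, and for all $0\leqs k\leqs2$ by Heap, Radziwi{\l\l} and Soundararajan \cite{HRS}, whose implied constant is unspecified. Related methods have since been applied to products of $L$-functions \cite{Hag} and to large deviations \cite{AB,HH}. For $k>2$ the available bounds still lose a power of $T$; see \cite{dFP} for recent progress.

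Explicit constants over a range of real $k$ are known on the Riemann Hypothesis. Under that assumption Conrey and Ghosh \cite{CG} proved a lower bound with the constant $\mathfrak S_k/\Gamma(k^2+1)$, and Heath-Brown \cite{HB2} proved an upper bound with the constant $2\mathfrak S_k/((2-k)\Gamma(k^2+2))$ for $0<k<2$. We give an unconditional upper bound that is close to the conjecture in the whole range of \cite{HRS}. For $0\leqs a\leqs1$ define
\begin{align*}
\delta(a)&=a(1-a)(1.26-1.73a+1.09a^2),\\
\delta(1+a)&=a(1-a)(0.83-0.36a+0.24a^2).
\end{align*}

\begin{theorem}\label{main}
Uniformly for $0\leqs k\leqs2$, as $T\to\infty$,
$$
I_k(T)\leqs\big(e^{\delta(k)}+o(1)\big)c_kT(\log T)^{k^2}.
$$
In particular there is an absolute constant $T_0$ such that, for $T\geqs T_0$ and $0\leqs k\leqs2$,
$$
I_k(T)\leqs\tfrac65\,c_kT(\log T)^{k^2}.
$$
\end{theorem}

Heath-Brown's conditional constant is smaller than ours in much of the range, but it is unbounded as $k\to2$, whereas ours tends to $c_2$. We do not reach the constant $c_k$ itself at any fixed non-integral $k$, and we prove nothing for $k>2$. Near $k=1$, however, the method gives an asymptotic formula, with no condition on the rate at which $k$ tends to $1$.

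\begin{theorem}\label{asymp}
If $k=k(T)\to1$ as $T\to\infty$, then $I_k(T)\sim T(\log T)^{k^2}$.
\end{theorem}

As in \cite{HRS}, the fractional moment is compared with integral moments twisted by short Dirichlet polynomials, and the deepest input is the twisted fourth moment of Bettin, Bui, Li and Radziwi{\l\l} \cite{BBLR}. We make the comparison by the complex interpolation method of Hirschman \cite{Hi} and Stein \cite{St}. Complex interpolation has also been used recently in \cite{X}, to bound moments of character sums and zeta sums between the second and the fourth. Here we interpolate a family of polynomials that imitates $|\zeta|^w$ and is exactly constant at $w=0$. No exceptional sets arise, and the polynomials can be long enough to give a good constant.

\section{Plan of the proof of Theorem \ref{main}}\label{plan}

Write $L=\log T$, and abbreviate $|\zeta(\frac12+it)|$ to $|\zeta|$. Fix a smooth function $\Phi\geqs0$, supported in $[1/2,4]$ and with integral $1$, and put
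$$
\M(F)=\frac1T\int_{\mathbb R}F(t)\Phi\Big(\frac tT\Big)dt .
$$
Set $\theta_1=1/2$ and $\theta_2=1/8$. Our construction depends on parameters
$$
D\in\{1,2\},\qquad 0<\theta<\theta_D,\qquad 0\leqs k\leqs D,\qquad j\in\{0,\dots,D-1\}.
$$
Implied constants may depend on $\theta$ and $\Phi$, but never on $k$.

We work in the strip $k-j-1\leqs\Re w\leqs k-j$. A point on its boundary will be written $w=k-r+iy$, with $r=j$ on the right edge and $r=j+1$ on the left edge. Define
$$
\nu=\nu(w)=\frac12+\frac{(k-j-1)(w-k+j)-jw}{D},
$$
and on the edges put $\mu=\nu+rw/D$. Then
\begin{equation}\label{mu}
\mu=\frac12+\frac{i(k-j-1)y}{D}\quad(r=j),\qquad\quad \mu=\frac12+\frac{i(k-j)y}{D}\quad(r=j+1).
\end{equation}
Since $r(k-r)/D\leqs1/2$, we have $\Re\nu\geqs0$ on both edges, and hence throughout the strip.

For $x\geqs1$ let
\begin{equation}\label{v}
v(x)=\frac1{2\pi i}\int_{(1)}x^{-z/L}\frac{e^{\theta z}}{z^{1+\nu}(1+z/L)}\,dz .
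\end{equation}
Moving the line to the right shows that $v(x)=0$ for $x\geqs T^\theta$. Put $V(m,n)=v(mn)$ if $D=1$, and $V(m,n)=v(m)v(n)$ if $D=2$. With $\alpha=w/2$, define
$$
e_w(m,n)=\sum_{l\mid(m,n)}\tau_{-\alpha^2}(l)\tau_\alpha\Big(\frac ml\Big)\tau_\alpha\Big(\frac nl\Big),\qquad
E_w(t)=L^{\alpha^2}\sum_{m,n}\frac{e_w(m,n)V(m,n)}{m^{1/2+it}n^{1/2-it}} .
$$
One should think of $E_w$ as a truncation of $\zeta(\frac12+it)^{\alpha}\zeta(\frac12-it)^{\alpha}$. The sum over $l$ removes the contribution of common factors of $m$ and $n$, and $L^{\alpha^2}$ restores its expected size. This device makes the mean square of $E_w$ computable in closed form. At $w=0$ only the term $m=n=1$ survives, so that $E_0(t)=v(1)^D$ for all $t$.

For $0<a<1$, let $\E_a$ denote the average over $y\in\mathbb R$ with respect to the probability density
$$
\rho_a(y)=\frac{\sin\pi a}{2a(\cosh\pi y+\cos\pi a)} .
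$$
Note that $\rho_a(y)\ll e^{-\pi|y|}$ for $|y|\geqs1$, uniformly in $a$. We always write $b=1-a$. For a function $F$ on the two edges, set
$$
\E F=b\,\E_bF(k-j+iy)+a\,\E_aF(k-j-1+iy).
$$
This is the average with respect to harmonic measure at the point $w_0=k-j-a$.

Theorem \ref{main} rests on three propositions, which are proved in the following sections. The first is the interpolation inequality.

\begin{proposition}\label{interp}
For $0<a<1$ and $w_0=k-j-a$,
$$
\log\M\big(|\zeta|^{2(j+a)}|E_{w_0}|^2\big)\leqs\E\log\M\big(|\zeta|^{2r}|E_w|^2\big).
$$
\end{proposition}

The second bounds the mean values on the right. For $w=k-r+iy$ on either edge, put
$$
\kappa=\frac{|w|^2}{2D},\qquad J=\frac{\theta^{1+\kappa}}{|\Gamma(1+\mu)|^2\,\Gamma(2+\kappa)},\qquad
X=-\frac{4\theta}{2+\kappa}\Re\frac{w}{1+\mu}.
$$
Define $P_0=1$, $P_1=1+X$ and, when $D=2$,
$$
P_2=1+4X+\frac{|w|^2}{6}+\frac{|w|^3}{54}+\frac{|w|^4}{1296}+\frac{|\Re w|+2|w|^2}{840}.
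$$
From $2+\kappa\geqs2|w|/\sqrt D$ we get $|X|\leqs\frac43\theta\sqrt D$. Hence $P_r\geqs1/20$ whenever $\theta\leqs\theta_D$.

\begin{proposition}\label{mean}
Let $w=k-r+iy$ lie on either edge. Uniformly in $k$ and in bounded $y$,
$$
\M\big(|\zeta|^{2r}|E_w|^2\big)\leqs(1+o(1))\,\mathfrak S_k\,g_rJ^DP_r\,L^{k^2}.
$$
Moreover there is a constant $C$ such that, for large $T$ and all real $y$, the left side is at most $\exp((2+|y|)^C)L^{k^2}$.
\end{proposition}

The third is an inequality between explicit functions.

\begin{proposition}\label{num}
Let $k=j+a$ with $j\in\{0,1\}$ and $0<a<1$. Take $D=j+1$, and put $\theta=\theta_D$ in the definitions of $J$ and $P_r$. Then
\begin{equation}\label{numeq}
\E\log(g_rJ^DP_r)-2D\log\frac{\theta^{\nu(0)}}{\Gamma(1+\nu(0))}\leqs\log g_k+\delta(k).
\end{equation}
Further, $\delta(k)<0.18$ for $0\leqs k\leqs2$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
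By continuity it is enough to prove the bound uniformly for non-integral $k$. Write $k=j+a$ and take $D=j+1$, so that $w_0=0$ and $\nu(0)=\frac12+ab/D$. Dominated convergence in \eqref{v} gives, uniformly in $k$,
$$
E_0=(1+o(1))\Big(\frac{\theta^{\nu(0)}}{\Gamma(1+\nu(0))}\Big)^D .
$$
We insert Proposition \ref{mean} into Proposition \ref{interp}, using its first part for $|y|\leqs Y$ and its second part for $|y|>Y$. Since $\log(g_rJ^DP_r)\ll(1+|y|)^3$ and the densities decay exponentially, the range $|y|>Y$ causes an error that tends to $0$ as $Y\to\infty$, uniformly in $k$ and $T$. Thus
$$
\log\frac{\M(|\zeta|^{2k})}{\mathfrak S_kL^{k^2}}\leqs\E\log(g_rJ^DP_r)-2D\log\frac{\theta^{\nu(0)}}{\Gamma(1+\nu(0))}+o(1).
$$
The main term is continuous in $\theta$ at $\theta_D$, uniformly in $k$. Given $\varepsilon>0$, take $\theta$ sufficiently close to $\theta_D$, and choose $\Phi$ with $\Phi\geqs1-\varepsilon$ on $[1,2]$. Proposition \ref{num} now gives the first assertion. The second follows because $e^{0.18}<6/5$.
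\end{proof}

\section{Proof of Proposition \ref{interp}}

We write $U\lesssim U'$ to mean that $|U|\leqs\exp((2+|w|)^C)U'$, where $C$ depends at most on $\theta$, $\Phi$ and a small fixed $\varepsilon>0$.

If $R\geqs\max(2,|\lambda|)$, then $|\tau_\lambda(p^n)|\leqs\min(R^n,(n+1)^R)$. Use the first bound when $p^\varepsilon\geqs R$ and the second otherwise. This gives $|\tau_\lambda(m)|\leqs\exp(R^{O_\varepsilon(1)})m^\varepsilon$. In the strip we also have $|L^{\alpha^2}|\leqs L$ and $v(x)\lesssim\log L$. Therefore the coefficients of $E_w$ satisfy
\begin{equation}\label{coef}
c(m,n):=L^{\alpha^2}e_w(m,n)V(m,n)\lesssim T^\varepsilon .
\end{equation}
They are holomorphic in $w$, symmetric in $m$ and $n$, and supported on $mn\leqs T^{D\theta}$.

Away from the zeros of $\zeta$, put $F_w(t)=|\zeta|^{k-w}E_w(t)$, and let $H(w)=\M(F_w\overline{F_{w_0}})$. As $\Re(k-w)\geqs0$, the function $H$ is continuous on the closed strip and holomorphic inside it. For fixed $T$, \eqref{coef} bounds $\log|H(w)|$ above by a polynomial in $|w|$. For such functions Hirschman's form of the three lines theorem (\cite{Hi}, or \cite[Chapter V, Lemma 4.2]{SW}) states that
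$$
\log|H(w_0)|\leqs\E\log|H(w)| .
$$
On the edges, Cauchy--Schwarz gives $|H(w)|^2\leqs H(w_0)\,\M(|\zeta|^{2r}|E_w|^2)$. Since $H(w_0)=\M(|\zeta|^{2(j+a)}|E_{w_0}|^2)$, the proposition follows.

\section{Twisted moments}

Let $r\in\{0,1,2\}$, $\mathbf x=(x_1,\dots,x_r)$ and $\mathbf x'=(x_1',\dots,x_r')$. When these variables have positive real parts, put
$$
Z(m,n)=\sum_{mu_1\cdots u_r=nu_1'\cdots u_r'}\ \prod_{i\leqs r}u_i^{-1/2-x_i}(u_i')^{-1/2-x_i'}.
$$
This depends only on $m/n$, and for $r=0$ it is the indicator function of $m=n$. For $r\geqs1$ it has a meromorphic continuation. Indeed $Z(1,1)=\prod_{i,l}\zeta(1+x_i+x_l')$, divided when $r=2$ by $\zeta(2+x_1+x_2+x_1'+x_2')$. For coprime $m$ and $n$, the quotient $Z(m,n)/Z(1,1)$ is a product over $p^h\,\|\,mn$ of factors which, for $|x_i|,|x_i'|\leqs1/(2L)$, are holomorphic and
\begin{equation}\label{local}
\ll(h+1)p^{-h(1/2-1/(2L))}.
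\end{equation}
With $\Delta$ denoting the Vandermonde determinant, define
$$
R_r(m,n;t)=\frac1{r!^2(2\pi i)^{2r}}\oint Z(m,n)\Delta(\mathbf x,-\mathbf x')^2\prod_{i\leqs r}\Big(\frac t{2\pi}\Big)^{(x_i+x_i')/2}\frac{dx_i\,dx_i'}{(x_ix_i')^{2r}} .
$$
The factor $\Delta^2$ cancels the poles of $Z$, so we may take every contour to be the circle of radius $1/(2L)$ about $0$.

We use the following form of \cite[Theorem 1.1]{BBLR}, in which the six main terms have been combined by \cite[Lemma 2.5.1]{CFKRS}, as in \cite[Proposition 4]{HRS}. If $|\beta_m|,|\beta_n'|\leqs1$, then
\begin{equation}\label{fourth}
\sum_{m,n\leqs T^\vartheta}\frac{\beta_m\beta_n'}{\sqrt{mn}}\,\M\Big(|\zeta|^4\Big(\frac nm\Big)^{it}-R_2(m,n;t)\Big)\ll T^{-1/2+2\vartheta+\varepsilon}+T^{-1/4+\vartheta+\varepsilon}.
\end{equation}

\begin{lemma}\label{twist}
There is a constant $\eta>0$ such that, for $0\leqs r\leqs D$ and $w$ in the strip,
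$$
\M\big(|\zeta|^{2r}|E_w|^2\big)-\sum_{m_1,n_1,m_2,n_2}\frac{c(m_1,n_1)\overline{c(m_2,n_2)}}{\sqrt{m_1n_1m_2n_2}}\M\big(R_r(m_1m_2,n_1n_2;t)\big)\lesssim T^{-\eta}.
$$
For $r=1$ the same holds with the factor $\overline{E_w}$ replaced by $1$.
\end{lemma}

\begin{proof}
By the symmetry of $c$, the expansion of $|E_w|^2$ consists of the terms $(n/m)^{it}$, where $m=m_1m_2$ and $n=n_1n_2$, with the coefficients displayed. Here $mn\leqs T^{1-\eta_0}$, with $\eta_0=1-2D\theta>0$. Recall that $|\log(m/n)|\gg(mn)^{-1/2}$ for $m\neq n$. The case $r=0$ then follows on integrating by parts repeatedly.

For $r=1$ we use the approximate functional equation \cite[Lemma 1]{BCR}:
$$
|\zeta|^2=2\sum_{u,u'}\frac{(u'/u)^{it}}{\sqrt{uu'}}W\Big(\frac{2\pi uu'}t\Big)+O(T^{-2/3}),\qquad W(x)=\frac1{2\pi i}\int_{(2)}x^{-s}(1-4s^2)e^{s^2}\frac{ds}s .
$$
The error term is acceptable because $E_w\lesssim T^{1/4+\varepsilon}$. Terms with $uu'>T^{1+\eta_0/2}$ are negligible. So are the remaining terms with $mu\neq nu'$, since for them $|\log(mu/nu')|\gg T^{-1+\eta_0/4}$. If $m/n=m_0/n_0$ in lowest terms, then the terms with $mu=nu'$ give
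$$
\frac2{\sqrt{m_0n_0}}\sum_{l\geqs1}\frac1lW\Big(\frac{2\pi m_0n_0l^2}t\Big)=\frac1{\sqrt{m_0n_0}}\Big(\log\frac t{2\pi m_0n_0}+2\gamma\Big)+O(T^{-10}),
$$
on moving the line of integration far to the left. The main term equals $R_1(m,n;t)$, since here $Z(m,n)=n_0^{-1/2-x_1}m_0^{-1/2-x_1'}\zeta(1+x_1+x_1')$. This argument also proves the last assertion.

For $r=2$ we have $D=2$, and so
$$
E_w(t)=L^{\alpha^2}\sum_{l\leqs T^\theta}\frac{\tau_{-\alpha^2}(l)}lA_l(\tfrac12+it)A_l(\tfrac12-it),\qquad A_l(s)=\sum_m\frac{\tau_\alpha(m)v(lm)}{m^s}.
$$
Thus $|E_w|^2$ is a linear combination, with total weight $\lesssim T^\varepsilon$, of products $B(\frac12+it)B(\frac12-it)$, where $B(s)=A_l(s)\overline{A_{l'}(\bar s)}$. Each $B$ has length at most $T^{2\theta}$ and coefficients $\lesssim T^\varepsilon$. Now apply \eqref{fourth} with $\vartheta=2\theta<1/4$.
\end{proof}

\section{Proof of Proposition \ref{mean}}\label{proofmean}

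In the sum of Lemma \ref{twist}, express the weights by \eqref{v}. We attach the variables $z_1,z_1',z_2,z_2'$ to $m_1,n_1,m_2,n_2$ respectively. If $D=2$ there are four integrations. If $D=1$ there are two, and $z_1'=z_1$, $z_2'=z_2$. The integrals in $z_2$ and $z_2'$ have $\bar\nu$ in place of $\nu$. Put
$$
(\lambda_1,\dots,\lambda_{r+2})=(\alpha,\bar\alpha,1,\dots,1),\qquad \mathbf s=\Big(\frac{z_1}L,\frac{z_2}L,\mathbf x\Big),\qquad \mathbf s'=\Big(\frac{z_1'}L,\frac{z_2'}L,\mathbf x'\Big),
$$
and note that $\sum\lambda_i=k$. Inside the integrals we find the series
\begin{equation}\label{series}
\sum_{m_1,n_1,m_2,n_2}\frac{e_w(m_1,n_1)e_{\bar w}(m_2,n_2)Z(m_1m_2,n_1n_2)}{m_1^{1/2+s_1}n_1^{1/2+s_1'}m_2^{1/2+s_2}n_2^{1/2+s_2'}} .
\end{equation}
After division by $Z(1,1)$ it converges absolutely for $|x_i|,|x_i'|\leqs1/(2L)$, because by \eqref{local} it is majorized by an Euler product with factors $1+O_w(p^{-1-1/(2L)})$. This justifies the interchange of sums and integrals. It also allows us to evaluate \eqref{series} for $\Re x_i,\Re x_i'>0$ and then continue analytically.

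Since $Z(m,n)$ depends only on $m/n$, the sums over $l$ in $e_w$ and $e_{\bar w}$ factor out as $\zeta(1+s_1+s_1')^{-\alpha^2}\zeta(1+s_2+s_2')^{-\bar\alpha^2}$. What remains is
$$
\prod_p\int_0^{2\pi}\prod_{l}\Big(1-\frac{e^{i\phi}}{p^{1/2+s_l}}\Big)^{-\lambda_l}\Big(1-\frac{e^{-i\phi}}{p^{1/2+s_l'}}\Big)^{-\lambda_l}\frac{d\phi}{2\pi}
=\mathcal A(\mathbf s,\mathbf s')\prod_{i,l}\zeta(1+s_i+s_l')^{\lambda_i\lambda_l},
$$
say. Let $R=2+|w|$, and suppose that all $s_i$ and $s_i'$ have real part at least $-1/10$. The Euler factors of $\mathcal A$ are then $1+O(R^4p^{-8/5})$ for $p>R^{10}$, and are at most $\exp(O(R^2))$ in modulus for every $p$. Hence in this region $\mathcal A$ is continuous, jointly with $w$, and $\mathcal A\lesssim1$. Also $\mathcal A(\mathbf 0,\mathbf 0)=\mathfrak S_k$. We conclude that $L^{\alpha^2+\bar\alpha^2}$ times \eqref{series} equals
\begin{equation}\label{product}
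L^{k^2}\mathcal A(\mathbf s,\mathbf s')\prod_{(i,l)\neq(1,1),(2,2)}\Big(\frac{\zeta(1+s_i+s_l')}L\Big)^{\lambda_i\lambda_l}.
\end{equation}

Now substitute $x_i=\xi_i/L$ and $x_i'=\xi_i'/L$, so that $|\xi_i|=|\xi_i'|=1/2$. The form $\Delta^2\prod dx_i\,dx_i'/(x_ix_i')^{2r}$ is invariant under this scaling. In order to let $T\to\infty$ we need a majorant for the integrand. The factors of \eqref{product} with $i,l\geqs3$ are bounded after multiplication by $\Delta(\boldsymbol\xi,-\boldsymbol\xi')^2$. Those with $\{i,l\}=\{1,2\}$ have modulus at most $1$, as $\zeta(1+2/L)\leqs L$. For the others we use the classical estimate \cite[Theorem 6.7]{MV}
$$
\log\zeta(1+s)=\log(1+1/s)+O\big(\log\log(16+|s|)\big)\qquad(0<\Re s\leqs1).
$$
It shows that those containing a given integration variable $z$, multiplied by the kernel from \eqref{v}, are
$$
\lesssim\Big|\frac{1+z/L}z\Big|^{r(k-r)/D}\frac{(\log(16+|z|/L))^{O(R)}}{|z|^{1+\Re\nu}|1+z/L|}\lesssim|z|^{-3/2}.
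$$
Here we used $\Re\mu=1/2$ and $r(k-r)/D\leqs1/2$. This majorant is integrable, and the second assertion of the proposition follows.

For bounded $y$, dominated convergence now shows that $L^{-k^2}\M(|\zeta|^{2r}|E_w|^2)$ tends uniformly to
\begin{equation}\label{limit}
\frac{\mathfrak S_k}{(2\pi i)^{2D}}\int\frac{\Pi_r}{(z_1+z_2')^{|\alpha|^2}(z_1'+z_2)^{|\alpha|^2}}\prod_{z\in\{z_1,z_1'\}}\frac{e^{\theta z}dz}{z^{1+\mu}}\prod_{z\in\{z_2,z_2'\}}\frac{e^{\theta z}dz}{z^{1+\bar\mu}} ,
\end{equation}
where each product has $D$ factors and
\begin{gather*}
\Pi_r=\frac1{r!^2(2\pi i)^{2r}}\oint\frac{\Delta(\boldsymbol\xi,-\boldsymbol\xi')^2}{\prod_{i,l}(\xi_i+\xi_l')}\prod_{i\leqs r}f(\xi_i)\tilde f(\xi_i')\frac{d\xi_i\,d\xi_i'}{(\xi_i\xi_i')^{2r}},\\
f(\xi)=e^{\xi/2}\Big(1+\frac\xi{z_1'}\Big)^{-\alpha}\Big(1+\frac\xi{z_2'}\Big)^{-\bar\alpha},\qquad
\tilde f(\xi)=e^{\xi/2}\Big(1+\frac\xi{z_1}\Big)^{-\alpha}\Big(1+\frac\xi{z_2}\Big)^{-\bar\alpha}.
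\end{gather*}
Let $f_n$, $\tilde f_n$ and $h_n$ be the Taylor coefficients of $f(\xi)$, $\tilde f(\xi)$ and $f(\xi)/\tilde f(-\xi)$. Computing the residues gives $\Pi_0=1$, $\Pi_1=f_1+\tilde f_1=h_1$, and
\begin{align*}
\Pi_2={}&(f_2^2-f_1f_3)+(f_1f_2-f_3)\tilde f_1+f_2(\tilde f_1^2-\tilde f_2)+(f_1^2-f_2)\tilde f_2\\
&+f_1(\tilde f_1\tilde f_2-\tilde f_3)+(\tilde f_2^2-\tilde f_1\tilde f_3)=h_2^2-h_1h_3 .
\end{align*}
We have $f(\xi)/\tilde f(-\xi)=\exp(\xi-\sum_{n\geqs1}U_n\xi^n/n)$, where
$$
U_n=\frac\alpha{z_1^n}+\frac{\bar\alpha}{z_2^n}-(-1)^n\Big(\frac\alpha{(z_1')^n}+\frac{\bar\alpha}{(z_2')^n}\Big).
$$
Therefore
\begin{equation}\label{Pi}
\Pi_1=1-U_1,\qquad 12\,\Pi_2=(1-U_1)^4+3U_2^2+4(1-U_1)U_3 .
\end{equation}

It remains to integrate in the $z$ variables. For $\Re\mu_1,\Re\mu_2>0$ and $\kappa>0$,
\begin{align*}
\frac1{(2\pi i)^2}\int_{(1)}\int_{(1)}\frac{e^{\theta(z+z')}\,dz\,dz'}{z^{1+\mu_1}(z')^{1+\mu_2}(z+z')^\kappa}
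&=\int_0^\theta\frac{u^{\kappa-1}(\theta-u)^{\mu_1+\mu_2}\,du}{\Gamma(\kappa)\Gamma(1+\mu_1)\Gamma(1+\mu_2)}\\
&=\frac{\theta^{\mu_1+\mu_2+\kappa}\,\Gamma(1+\mu_1+\mu_2)}{\Gamma(1+\mu_1)\Gamma(1+\mu_2)\Gamma(1+\mu_1+\mu_2+\kappa)},
\end{align*}
and the last formula holds for $\kappa=0$ as well. At $(\mu_1,\mu_2)=(\mu,\bar\mu)$ its value is $J$. Inserting $z^{-m}(z')^{-n}$ multiplies that value by
\begin{equation}\label{mono}
\frac{\theta^{m+n}}{(1+\mu)_m(1+\bar\mu)_n}\cdot\frac{(2)_{m+n}}{(2+\kappa)_{m+n}},
\end{equation}
where $(x)_n$ is the rising factorial. Thus \eqref{limit} equals $\mathfrak S_kJ^D\langle\Pi_r\rangle$, where the linear functional $\langle\cdot\rangle$ is given on monomials by applying \eqref{mono} to each of the $D$ pairs of coupled variables. In particular $\langle U_1\rangle=-X$. This settles the cases $r=0$ and $r=1$.

Finally let $r=2$, so that $D=2$ and $\theta<1/8$. We have $(3/2)_{m+n}\geqs(3/2)_m(3/2)_n$. So by \eqref{mono}, the functional of a product of the $U_n$ is bounded in modulus by replacing each $U_n$ with $2|w|\theta^n/(3/2)_n$. For $n=1,2,3$ these numbers are at most $|w|/6$, $|w|/120$ and $|w|/3360$. Hence \eqref{Pi} gives
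$$
12\langle\Pi_2\rangle\leqs1+4X+\frac{|w|^2}6+\frac{|w|^3}{54}+\frac{|w|^4}{1296}+\frac{|w|^2}{4800}+\frac{|w|^2}{5040}+4|\langle U_3\rangle| .
$$
By \eqref{mu} we have $|\Im\mu|\leqs|y|/2$, so the argument of $(1+\mu)_3$ is at most $|y|$ in absolute value. It follows that
$$
4|\langle U_3\rangle|\leqs8\theta^3\Big|\Re\frac w{(1+\mu)_3}\Big|\leqs\frac{|\Re w|+y^2}{840}.
$$
Therefore $\langle\Pi_2\rangle\leqs g_2P_2$, which completes the proof.

\section{Proof of Proposition \ref{num}}

Put $q=ab\leqs1/4$, so that $\nu(0)=\frac12+q/D$. On the right edge $w=a+iy$ and $\mu=\frac12-iby/D$. On the left edge $w=-b+iy$ and $\mu=\frac12+iay/D$. The Fourier transform of $\rho_a$ is $\sinh(a\xi)/(a\sinh\xi)$, whence
\begin{equation}\label{ymom}
\E_ay^2=\frac{1-a^2}3,\qquad\E_ay^4=\frac{7-3a^2}5\,\E_ay^2 .
\end{equation}
We estimate in turn the contributions of $J$, of $P_r$ and of $g_k$.

\begin{lemma}\label{gamma}
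We have
$$
D\,\E\log J-2D\log\frac{\theta^{\nu(0)}}{\Gamma(1+\nu(0))}\leqs q\Big(\log\frac1\theta-0.3498+0.4715\,\frac{1-q}D\Big).
$$
\end{lemma}

\begin{proof}
Write $w=x+iy$. As $\E$ is harmonic measure at $0$, we have $\E\Re w^n=0$ for $n\geqs1$. Combine this and \eqref{ymom} with the identities
$$
|w|^2+\Re w^2=2x^2,\quad |w|^4-\Re w^4=8x^2y^2,\quad |w|^6+\Re w^6=2x^6-12x^4y^2+18x^2y^4 .
$$
We obtain $\E|w|^2=2q$, $\E|w|^4=\frac83q(1-q)$ and $\E|w|^6=\frac{16}5q(2-2q+q^2)\leqs\frac52\E|w|^4$. Hence, using \eqref{ymom} again for the last formula,
$$
\E\kappa=\frac qD,\qquad\E\kappa^2=\frac{2q(1-q)}{3D^2},\qquad\E\kappa^3\leqs\frac54\E\kappa^2,\qquad\E(\Im\mu)^2=\frac{q(2-5q)}{3D^2}.
$$
The powers of $\theta$ therefore contribute $q\log(1/\theta)$.

Let $\psi=\Gamma'/\Gamma$. Taylor's theorem and the product formula for $\Gamma$ give
$$
2\log\frac{\Gamma(1+\nu(0))}{|\Gamma(1+\mu)|}\leqs2\psi(\tfrac32)\frac qD+\psi'(\tfrac32)\Big(\frac{q^2}{D^2}+(\Im\mu)^2\Big),
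$$
and the last bracket has mean $2q(1-q)/(3D^2)$. Since $u-\log(1+u)\geqs u^2/(2+4u/3)$ for $u\geqs0$, we also have
$$
\log\Gamma(2+\kappa)=(1-\gamma)\kappa+\sum_{n\geqs2}\Big(\frac\kappa n-\log\Big(1+\frac\kappa n\Big)\Big)\geqs(1-\gamma)\kappa+(\zeta(2)-1)\frac{\kappa^2}{2+2\kappa/3}.
$$
By Cauchy--Schwarz, the last fraction has mean at least $(\E\kappa^2)^2/\E(2\kappa^2+\frac23\kappa^3)\geqs\frac6{17}\E\kappa^2$. So the gamma factors contribute at most
$$
q\big(2\psi(\tfrac32)-1+\gamma\big)+\frac{q(1-q)}D\cdot\frac23\Big(\psi'(\tfrac32)-\frac6{17}(\zeta(2)-1)\Big).
$$
As $\psi(\frac32)=2-\gamma-2\log2$ and $\psi'(\frac32)=\pi^2/2-4$, the coefficients of $q$ and of $q(1-q)/D$ are $-0.349804\ldots$ and $0.47145\ldots$.
\end{proof}

\begin{lemma}\label{poly}
If $D=1$, then $\E_aP_1\leqs1+\frac59b$ on the left edge. If $D=2$, then $\E_bP_1\leqs1-\frac18a$ on the right edge, and $\E_aP_2\leqs(1+\frac13b)(1+\frac25b)$ on the left edge.
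\end{lemma}

\begin{proof}
Put $u_1=2a/(3bD)$, $u_2=4a^2/(9D^2)$ and $u_3=1/(4D+b^2)$. On the left edge $X=2\theta H_a$, where
$$
H_a=\frac{2b}3\cdot\frac{1-\Lambda}{1+b^2/(4D)},\qquad 1-\Lambda=\frac{1-u_1y^2}{(1+u_2y^2)(1+u_3y^2)}.
$$
On the right edge $X=-2\theta H_b$, where $H_b$ is obtained by exchanging $a$ and $b$. We have
\begin{equation}\label{Lam}
\frac{(u_1+u_3)y^2}{(1+u_2y^2)(1+u_3y^2)}\leqs\Lambda\leqs(u_1+u_2+u_3)y^2 .
\end{equation}
The function $(1+u_2Y)^{-1}(1+u_3Y)^{-1}$ is convex for $Y\geqs0$. Apply Jensen's inequality to it, with $Y=y^2$ and the probability density $y^2\rho_a(y)/\E_ay^2$. By \eqref{ymom}, and since $a^2(7-3a^2)\leqs4$, this yields
\begin{equation}\label{Lamlow}
\E_a\Lambda\geqs\Big(\frac{2a(1+a)}{9D}+\frac{1-a^2}{3(4D+1)}\Big)\Big(1+\frac{16}{45D^2}\Big)^{-1}\Big(1+\frac7{20D}\Big)^{-1}.
\end{equation}

For $D=1$ the last two factors have product at least $6/11$, so
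$$
\E_a\Lambda\geqs\frac{2(3+10a+7a^2)}{165}\geqs\frac16-\frac{5b^2}{24}.
$$
The second inequality holds because $387a^2-390a+103$ has negative discriminant. Hence $\E_aH_a\leqs5b/9$, which is the first claim.

For $D=2$ the last two factors in \eqref{Lamlow} have product at least $3/4$, so
$$
\E_a\Lambda\geqs\frac{1+3a+2a^2}{36}\geqs\frac1{10}-\frac{9b^2}{80},
$$
because $121a^2-102a+29>0$. Hence $\E_aH_a\leqs3b/5$. In the other direction, \eqref{Lam} gives
$$
1-\frac3{2b}\E_aH_a\leqs\frac{b^2}8+\E_a\Lambda\leqs\frac{(1-a)^2}8+\frac{a(1+a)}9+\frac1{108}+\frac{1-a^2}{24}\leqs\frac14 ,
$$
since the quadratic is convex and is below $1/4$ at $a=0$ and $a=1$. Thus $\E_aH_a\geqs b/2$. Exchanging $a$ and $b$ proves the second claim.

On the left edge, \eqref{ymom} shows that $\E_a|w|^2=\frac23b(1+b)$ and $\E_a|w|^4\leqs\frac53\E_a|w|^2$. So $\E_a|w|^3\leqs\frac43\E_a|w|^2$ by Cauchy--Schwarz, and $|\Re w|=b\leqs\frac32\E_a|w|^2$. Therefore
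$$
\E_aP_2\leqs1+\frac{3b}5+\Big(\frac16+\frac2{81}+\frac5{3888}+\frac1{240}\Big)\E_a|w|^2\leqs1+\frac{3b}5+\frac{2b(1+b)}{15},
$$
and this is the third claim.
\end{proof}

\begin{lemma}\label{barnes}
For $0\leqs a\leqs1$,
$$
\log g_a\geqs qa(1.378-0.615a),\qquad\log g_{1+a}+a\log12\geqs q(1.639b+1.872a).
$$
\end{lemma}

\begin{proof}
Let $F(k)=\log g_k$. The product formula for $G$ gives
$$
F'(k)=2k\big(1+\psi(1+k)-2\psi(1+2k)\big)
$$
and, for $m\geqs3$ and $k\geqs 0$,
$$
\frac{(-1)^mF^{(m)}(k)}{(m-1)!}=\sum_{n\geqs1}\Big(\frac{2^mn}{(n+2k)^m}-\frac{2n}{(n+k)^m}\Big)=\sum_{n\text{ odd}}\frac{2^mn}{(n+2k)^m}>0 .
$$
By the remainder formula for Hermite interpolation, $F$ is therefore bounded below on $[0,1]$ by its interpolating polynomial at the nodes $0,0,\frac12,\frac12,1$. We have $F(0)=F'(0)=F(1)=0$, and
$$
F(\tfrac12)=2\log G(\tfrac32)=0.133863\ldots,\qquad F'(\tfrac12)=1+\gamma-2\log2=0.190921\ldots .
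$$
So this polynomial is $k^2(1-k)(1.3781\ldots-0.6144\ldots k)$, and the first bound follows.

Similarly, on $[1,2]$ the function $F(k)+(k-1)\log12$ is bounded below by its interpolating polynomial at the nodes $1,1,2,2$. The function vanishes at both endpoints. Its slopes there are $2(\gamma-1)+\log12=1.6393\ldots$ and $4(\gamma-\frac53)+\log12=-1.8728\ldots$. This gives the second bound.
\end{proof}

\begin{proof}[Proof of Proposition \ref{num}]
On each edge the mean of $\log P_r$ is at most the logarithm of the mean of $P_r$. Since $u^{-1}\log(1+u)$ is convex, for $c>0$ we have
$$
a\log(1+cb)\leqs q\big(ca+b\log(1+c)\big).
$$
Let $Q$ denote the left side of \eqref{numeq} minus $\log g_k$. If $j=0$, then Lemmas \ref{gamma}, \ref{poly} and \ref{barnes} give
\begin{align*}
Q/q&\leqs\log2-0.3498+0.4715(1-q)+\tfrac59a+b\log\tfrac{14}9-a(1.378-0.615a)\\
&\leqs1.257-1.735a+1.087a^2 .
\end{align*}
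If $j=1$, they give
\begin{align*}
Q/q&\leqs\log8-0.3498+0.2358(1-q)-\tfrac18+\tfrac{11}{15}a+b\log\tfrac{28}{15}-1.639b-1.872a\\
&\leqs0.826-0.359a+0.236a^2 .
\end{align*}
In both cases $Q\leqs\delta(k)$.

On $[0,1]$ the function $\delta$ is concave, with $\delta(0.36)<0.1794$ and $|\delta'(0.36)|<0.0002$. On $[1,2]$ we have $\delta''\leqs-1$, with $\delta(1.5)=0.1775$ and $\delta'(1.5)=-0.03$. Hence $\delta<0.18$ on $[0,2]$.
\end{proof}

\section{Proof of Theorem \ref{asymp}}

Since $\delta(k)\to0$ and $c_k\to1$, the upper bound is contained in Theorem \ref{main}. For the lower bound we may suppose that $k\neq1$. Write $2-k=j+a$ with $j\in\{0,1\}$ and $0<a<1$, and use the construction of Section \ref{plan} with $D=2$ and $\theta=1/9$. Then $w_0=2k-2\to0$ and $\nu(w_0)\to1/2$. By Cauchy--Schwarz,
\begin{equation}\label{CS}
\big|\M(|\zeta|^2E_{w_0})\big|^2\leqs\M(|\zeta|^{2k})\,\M\big(|\zeta|^{2(2-k)}|E_{w_0}|^2\big).
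\end{equation}

We bound the last factor by Propositions \ref{interp} and \ref{mean}. For any fixed $\varepsilon>0$, outside the segment $|y|\leqs\varepsilon$ of the edge $r=1$ the harmonic measure has density $\ll_\varepsilon|k-1|e^{-\pi|y|}$. By the second part of Proposition \ref{mean}, only that segment matters in the limit. On the edge $r=1$ we have $\mathfrak S_kg_1J^2P_1\to(4\theta/\pi)^2$ as $(k,y)\to(1,0)$. Thus
$$
\M\big(|\zeta|^{2(2-k)}|E_{w_0}|^2\big)\leqs(1+o(1))(4\theta/\pi)^2L^{k^2}.
$$

For the left side of \eqref{CS}, use the last assertion of Lemma \ref{twist}. Then follow Section \ref{proofmean} with $r=1$, omitting $z_2$, $z_2'$ and the exponent $\bar\alpha$. The remaining exponents are $\alpha=k-1$ and $1$. They again sum to $k$, so \eqref{product} again carries the factor $L^{k^2}$. For large $T$ the rest of the integrand is $\ll|z_1z_1'|^{-5/4}$. As $\alpha\to0$, both $\mathcal A$ and $\Pi_1$ tend to $1$. By dominated convergence,
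$$
L^{-k^2}\M(|\zeta|^2E_{w_0})\to\Big(\frac1{2\pi i}\int_{(1)}\frac{e^{\theta z}}{z^{3/2}}\,dz\Big)^2=\frac{4\theta}\pi .
$$
Now \eqref{CS} gives $\M(|\zeta|^{2k})\geqs(1+o(1))L^{k^2}$. The theorem follows on choosing $\Phi$ supported in $[1,2]$ with $\Phi\leqs1+\varepsilon$.

\end{document}
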